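\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Fixed points of the forced Euler equations]
{Fixed points of the forced Euler equations and Onsager's conjecture:
the critical Sobolev exponent is $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}


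\begin{abstract}
Stationary weak solutions of the three-dimensional incompressible Euler
equations with a force are studied. It is proved that for {\em every}
nonzero smooth solenoidal force of mean zero on the torus, a stationary
solution in $H^s$ with anomalous energy dissipation exists if and only if
$s<1/2$. Thus the exponent $5/6$, which is given by the classical energy
criteria and attained by the fixed point of the dyadic model, is not the
critical one for steady flows. In $W^{s,p}$, $4/3<p\le 3$, the critical
exponent is $1/p$. The solutions constructed below the threshold satisfy
the local energy inequality.
\end{abstract}

\maketitle

\section{Introduction}

A central problem in the theory of turbulence is to decide how regular a
solution of the three-dimensional Euler equations
\begin{equation}\label{E}
\begin{split}
&\frac{\partial u}{\partial t}+\Div(u\otimes u)+\nabla P=f,\\
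&\Div u=0
\end{split}
\end{equation}
can be and still dissipate energy. For H\"older spaces the answer is the
exponent $1/3$ predicted by Onsager \cite{O}; see \cite{CET}, \cite{I}.
The energy spectrum, however, is measured by the Sobolev spaces $H^s$.
On this scale the known condition for the energy balance has the exponent
$5/6$, which goes back to Sulem and Frisch \cite{SF}.

Cheskidov, Friedlander and Pavlovi\'c \cite{CFP} tested this exponent on
the dyadic model
\begin{equation}\label{dyadic}
\frac{da_j}{dt}=\lambda^{j-1}a_{j-1}^2-\lambda^ja_ja_{j+1}+f_j,
\qquad j\ge0,\quad a_{-1}=0,
\end{equation}
where $\lambda=2^{5/2}$ and $a_j^2$ stands for the energy at frequencies
$|k|\sim2^j$. When the lowest shell is forced, the model has the fixed
point $a_j=c\,2^{-5j/6}$. The force does positive work on it, so it
dissipates energy without viscosity, and it belongs to $H^s$ precisely for
$s<5/6$. Hence $5/6$ is sharp for the model. Whether the Euler equations
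behave in the same way was left open in \cite{CFP}.

The corresponding problem for stationary solutions of \eqref{E} was taken
up by Shvydkoy \cite{S1}, \cite{S2}. The natural candidates with the
scaling of $H^{5/6}$ are homogeneous of degree $-2/3$. He proved that,
when smooth away from the origin, they carry no energy flux, and he
suggested that the Euler equations may not admit such extremely
intermittent dissipative solutions.

In this article we determine the critical Sobolev exponent for fixed
points of the Euler equations on $\T^3$. A fixed point is called
{\em anomalous} if $\int f\cdot u\,dx\ne0$. For any nonzero smooth
divergence-free force $f$ of mean zero we prove the following.

\begin{itemize}
\item[(a)] There are infinitely many anomalous fixed points that satisfy
the local energy inequality and belong to $W^{s,p}$ for all $sp<1$. In
particular they lie in $H^s$ for all $s<1/2$, and in $B^s_{3,\infty}$ for
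all $s<1/3$.

\item[(b)] No fixed point in $H^{1/2}$ is anomalous. Hence $H^s$ contains
an anomalous fixed point if and only if $s<1/2$.

\item[(c)] More generally, for $4/3<p\le3$ the critical exponent in
$W^{s,p}$ is $s=1/p$. The classical criteria require $s\ge3/p-2/3$.

\item[(d)] The singular set of an anomalous fixed point that lies in every
$L^q$, $q<\infty$, has dimension at least $2$, and the value $2$ is
attained.
\end{itemize}

The usual proofs of energy conservation estimate the size of the energy
flux, and the model \eqref{dyadic} indicates that such estimates cannot
get below $5/6$. To prove (b) we use a structure that the model lacks,
namely Bernoulli's law. Above the exponent $1/2$, the set on which the
flux estimate fails is so small that almost no fluid passes through it.
Bounded functions of the head $P+|u|^2/2$ are therefore transported
correctly, and this is enough to force $\int f\cdot u\,dx=0$.

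The proof of (a) is a convex integration with no Reynolds stress
estimates. Each step solves the equations {\em exactly} outside a thin
neighbourhood of finitely many surfaces, and the part that has been solved
is never changed again. The amplitude grows by a fixed factor at each
step, and the thinness of the neighbourhood more than compensates for
this.

\subsection*{Organization of the paper}
Section~\ref{setting} contains the definitions, and Section~\ref{known}
recalls earlier results. Anomalous fixed points are constructed in
Section~\ref{existence}. Bernoulli's law for regular fixed points is proved
in Section~\ref{regular}, independently of the construction. In
Section~\ref{Onsager} we combine the two halves and compare the result with
the dyadic model.

\section{Fixed points of the Euler equations}\label{setting}

We work on $\T^3=\R^3/\Z^3$. Forces on $\T^3$ are time independent, square
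integrable, divergence-free and of mean zero. The last condition is
necessary for a fixed point to exist, and the gradient part of a force can
be put into the pressure. For $0<s<1$, the space $W^{s,p}$ consists of those
$u\in L^p$ for which
\[
\int_{|h|<2}\frac{\|u(\cdot+h)-u\|_{L^p}^p}{|h|^{3+sp}}\,dh<\infty,
\]
and $H^s=W^{s,2}$.

\subsection{Energy balance and Bernoulli's law}

\begin{defn}
A {\em fixed point} is a pair $u\in L^2$, $P\in L^1$ such that
\begin{equation}\label{SE}
\Div(u\otimes u)+\nabla P=f,\qquad \Div u=0
\end{equation}
in the sense of distributions. Its {\em head} is $H=P+|u|^2/2$. It is
{\em anomalous} if $\int f\cdot u\,dx\neq0$. It {\em satisfies the local
energy inequality} if $u\in L^3$ and
\[
D:=f\cdot u-\Div(Hu)\ge0 .
\]
\end{defn}

Since $-\Delta P=\Div\Div(u\otimes u)$, we automatically have
$P\in L^{q/2}$ if $u\in L^q$ with $2<q<\infty$. The distribution $D$ is the
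dissipation of Duchon and Robert \cite{DR}. Its total mass is
$\int f\cdot u\,dx$.

Classical solutions of \eqref{SE} satisfy $u\cdot\nabla H=f\cdot u$. We use
the following weak form of this identity.

\begin{defn}
A fixed point {\em obeys Bernoulli's law} if
\begin{equation}\label{bern}
\Div\big(\beta(H)u\big)=\beta'(H)\,f\cdot u
\qquad\text{for all }\beta\in C_c^\infty(\R).
\end{equation}
\end{defn}

\begin{lem}\label{l:bern}
A fixed point that obeys Bernoulli's law is not anomalous. If in addition
$u\in L^3$, then $D=0$.
\end{lem}

\begin{proof}
Take $\beta_n\in C_c^\infty(\R)$ with $\beta_n(t)=t$ for $|t|\le n$ and
$|\beta_n'|\le C$. Integrating \eqref{bern} gives
$\int\beta_n'(H)f\cdot u\,dx=0$, and we let $n\to\infty$. If $u\in L^3$,
then $Hu\in L^1$ and we can pass to the limit in \eqref{bern} itself.
\end{proof}

\subsection{The equations in linear form}
Following De Lellis and Sz\'ekelyhidi \cite{DS}, we separate the linear
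conservation laws from the nonlinear constraint. A {\em state} is a triple
$z=(v,S,J)$, where $v,J\in\R^3$ and $S$ is a symmetric matrix. These are
the fluxes of mass, momentum and energy. We put
$|z|=\max\{|v|,|S|,|J|\}$. An {\em Euler state} is a state of the form
\[
Z(u,P)=\Big(u,\ u\otimes u+P\,\Id,\ \big(P+\tfrac12|u|^2\big)u\Big).
\]
A fixed point satisfying the local energy inequality is then a field of
Euler states that solves
\begin{equation}\label{lin}
\Div v=0,\qquad \Div S=f,\qquad D[z]:=f\cdot v-\Div J\ge0 .
\end{equation}
Note that $D[z]$ is linear in $z$. A field of states is called
{\em divergence-free} if all three of its components are. A compactly
supported divergence-free field has integral zero, as one sees by testing
against linear functions.

\subsection{Mollifiers}
Fix a radial $\eta\in C_c^\infty(B_1)$ with $\eta\ge0$, $\int\eta=1$ and
$\eta>0$ on $\overline{B}_{1/2}$. Put $\eta_k(x)=2^{3k}\eta(2^kx)$. Let
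$\Gamma=-1/(4\pi|x|)$ and
\[
\Psi_k=\Gamma*\eta_k-\Gamma=2^k\Psi_0(2^k\,\cdot\,).
\]
By the mean value property, $\Psi_k$ is supported in the ball of radius
$2^{-k}$. Moreover,
\begin{equation}\label{Psi}
\Delta(w*\Psi_k)=w*\eta_k-w,\qquad
\|\Psi_k\|_{L^1}\le C4^{-k},\qquad \|\nabla\Psi_k\|_{L^1}\le C2^{-k},
\end{equation}
and $\Psi_{k+1}-\Psi_k$ is smooth.

\section{Energy conservation and anomalous dissipation}\label{known}

The results in this section are recalled for comparison and are not used in
the proofs. The commutator argument of Constantin, E and Titi \cite{CET},
in the sharp form due to Cheskidov, Constantin, Friedlander and Shvydkoy
\cite{CCFS}, gives the following for stationary solutions.

\begin{thm}\label{t:CET}
A fixed point with $u\in W^{1/3,3}$ has $D=0$.
\end{thm}

By Sobolev embedding this covers $W^{s,p}$ for $p\le3$ and
$s\ge3/p-2/3$, and in particular $H^{5/6}$. By interpolation it also covers
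{\em bounded} solutions in $W^{1/p,p}$, $1<p\le3$. The range
$1/2\le s<5/6$ of $H^s$ therefore concerns unbounded, concentrated velocity
fields. This is the regime that \eqref{dyadic} was designed to describe,
since the value $\lambda=2^{5/2}$ comes from saturating Bernstein's
inequality.

In the opposite direction, Isett \cite{I} constructed non-conservative
solutions of every H\"older exponent below $1/3$; see also \cite{BDSV}. On
the Sobolev scale Buckmaster, Masmoudi, Novack and Vicol \cite{BMNV} proved
the following.

\begin{thm}
For every $s<1/2$ there are weak solutions of \eqref{E} with $f=0$ that
belong to $C([0,T];H^s)$ and do not conserve energy.
\end{thm}

Novack and Vicol \cite{NV} combined this regularity with Besov regularity
$B^{\sigma}_{3,\infty}$ for $\sigma$ close to $1/3$. Giri, Kwon and Novack
\cite{GKN} obtained the local energy inequality in the latter spaces. All
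these solutions depend on time, and their oscillations are transported by
the flow.

Much less regularity has been reached for fixed points. Choffrut and
Sz\'ekelyhidi \cite{ChS} constructed bounded ones, and Huang \cite{H}
treated equations with source terms. Enciso, Pe\~nafiel-Tom\'as and
Peralta-Salas \cite{EPP} obtained unforced fixed points of class $C^\alpha$
for a small $\alpha>0$.

\section{Existence of anomalous fixed points}\label{existence}

\begin{thm}\label{t:exist}
Let $f$ be a smooth force, let $v_0$ be a smooth divergence-free field with
$\int f\cdot v_0\,dx>0$, and let $\varepsilon>0$. Then there is a fixed
point $(u,P)$ that satisfies the local energy inequality and has the
following properties:
\begin{itemize}
\item[(i)] $u\in W^{s,p}$ whenever $1\le p<\infty$ and $0<s<1/p$;
\item[(ii)] $u$ is $C^1$ outside a closed set of Hausdorff dimension at
most $2$;
\item[(iii)] $\|u-v_0\|_{H^{-1}}<\varepsilon$.
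\end{itemize}
\end{thm}

By (iii), $\int f\cdot u\,dx>0$ when $\varepsilon$ is small. If $f\neq0$ we
may take $v_0=tf$ with any $t>0$, which gives statement (a) of the
introduction.

Obtaining fractional regularity by weighing the area of interfaces against
the volume of the unfinished region is an idea used for models of
martensite by R\"uland, Zillinger and Zwicknagl \cite{RZZ}. We reach the
whole range $sp<1$ because the amplitude bound in Lemma~\ref{l:key} below
does not depend on how thin the unfinished region is.

Cubes are open and parallel to the axes, $\ell(K)$ is the side of the cube
$K$, and partitions into cubes are understood up to faces. We write
$Q=(0,1)^3$.

\subsection{Localization of divergence-free fields}
For a vector field $w$ and a symmetric matrix field $W$ define
\begin{align*}
\cL w&=\Delta w-\nabla\Div w,\\
\cL W&=\Delta W+(\Div\Div W)\Id-\nabla\Div W-(\nabla\Div W)^T .
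\end{align*}
On fields of states $\cL$ acts componentwise. Direct computation gives
$\Div\cL=0$.

\begin{lem}\label{l:glue}
Let $W$ be Lipschitz and divergence-free in an open set $\Omega$, with
$\Delta W\in L^\infty$, and let $\chi\in C_c^\infty(\Omega)$. Then
$\cL(\chi W)$ is divergence-free, it is compactly supported in $\Omega$, and
\[
|\cL(\chi W)-\chi\Delta W|
\le C\big(|\nabla\chi||\nabla W|+|\nabla^2\chi||W|\big)\quad\text{a.e.}
\]
\end{lem}

\begin{proof}
Use the product rule and $\Div(\chi W)=W\nabla\chi$.
\end{proof}

\begin{lem}\label{l:ext}
Let $K'\Subset K$ be cubes and $k\ge0$. Let $y\in C^{k+4}(\overline K)$ be
a divergence-free vector field or symmetric matrix field. Then there is a
divergence-free field $\tilde y\in C^k_c(K)$ of the same type with
$\tilde y=y$ on $K'$ and $\|\tilde y\|_{C^k}\le C(k,K,K')\|y\|_{C^{k+4}}$.
\end{lem}

\begin{proof}
Assume $K=Q$. It suffices to express $y$ through potentials and to multiply
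the potentials by a cutoff. A vector field is the curl of
$\int_0^1t\,y(tx)\times x\,dt$.

For a matrix field we use the Airy stresses
\[
\cA_{ij}\phi=(\partial_j^2\phi)\,e_i\otimes e_i
+(\partial_i^2\phi)\,e_j\otimes e_j
-(\partial_i\partial_j\phi)(e_i\otimes e_j+e_j\otimes e_i),\qquad i\ne j,
\]
which are divergence-free for every $\phi$. Let
$\phi_{ij}=-\int_0^{x_i}\int_0^{x_j}y_{ij}$. Then
$d=y-\sum_{i<j}\cA_{ij}\phi_{ij}$ is diagonal, divergence-free and of class
$C^{k+2}$. Hence $d_{ii}$ does not depend on $x_i$. Pick $j\ne i$ and
integrate $d_{ii}$ twice in $x_j$, starting from $x_j=0$. The resulting
function $\psi_i$ satisfies $\cA_{ij}\psi_i=d_{ii}\,e_i\otimes e_i$. All six
potentials are bounded in $C^{k+2}$ by $C\|y\|_{C^{k+4}}$.
\end{proof}

\subsection{Two families of exact solutions}
The first family is a piecewise constant version of the Mikado flows of
Daneri and Sz\'ekelyhidi \cite{DaS}. Their third moments were used to
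control the energy flux by De Lellis and Kwon \cite{DK}.

Consider the nine directions $e_i$ and $e_i\pm e_j$, $i<j$. For each of
them fix six closed geodesics of $\T^3$ in that direction, so that all $54$
geodesics are disjoint. Thicken them to disjoint round {\em pipes}, all of
the same volume $\sigma$.

\begin{lem}\label{l:mikado}
For every state $c$ with $|c|\le3$ there is a divergence-free field $M_c$
of Euler states on $\T^3$ with mean $c$. It is constant in each pipe,
constant outside the pipes, and bounded by an absolute constant.
\end{lem}

\begin{proof}
Let $c=(v,S,J)$. We take a constant pressure $P=-\Lambda$, and a velocity
that vanishes outside the pipes and is constant and parallel to the axis in
each pipe. Any such $Z(u,P)$ is divergence-free.

In four of the pipes with direction $e_i$ let $u$ equal $v_i/\sigma$,
$2b_i$, $-b_i$, $-b_i$ times $e_i$. In two further pipes of each of the
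nine directions $\xi$ let $u=\pm\alpha_\xi\xi$. In the remaining pipes let
$u=0$. The mean of $u$ is $v$. The other two components of $Z(u,P)$ have
means $J$ and $S$ provided that
\begin{align}
3\sigma b_i^3&=J_i+\Lambda v_i-\frac{v_i^3}{2\sigma^2},\label{mk1}\\
2\sigma\sum_\xi\alpha_\xi^2\,\xi\otimes\xi
&=T:=S+\Lambda\,\Id-\sum_i\Big(\frac{v_i^2}{\sigma}+6\sigma b_i^2\Big)
e_i\otimes e_i .\label{mk2}
\end{align}
Define $b_i$ by \eqref{mk1}. Then $T=\Lambda\,\Id+O(\Lambda^{2/3})$, so $T$
is diagonally dominant if $\Lambda$ is a large absolute constant. We have
\[
T=\sum_{i<j}|T_{ij}|\,(e_i\pm e_j)\otimes(e_i\pm e_j)
+\sum_i\Big(T_{ii}-\sum_{j\ne i}|T_{ij}|\Big)e_i\otimes e_i,
\]
where $\pm$ is the sign of $T_{ij}$. All coefficients are nonnegative, so
\eqref{mk2} can be solved.
\end{proof}

The second family absorbs the force locally. As in Alber's treatment of the
inflow problem \cite{A}, we transport the vorticity along a nearly uniform
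stream.

\begin{lem}\label{l:local}
Let $e$ be a unit vector, and let $g$ be a vector field with
$\|g\|_{C^7(\R^3)}$ smaller than a suitable absolute constant. Then the
system $u\cdot\nabla u+\nabla P=g$, $\Div u=0$ has a solution in the ball
$B_2$ with
\[
\|u-e\|_{C^4(B_2)}+\|P\|_{C^4(B_2)}\le C\|g\|_{C^7}.
\]
\end{lem}

\begin{proof}
After a rotation, $e=e_3$. Fix $\zeta\in C_c^\infty(B_3)$ equal to $1$ on
$B_2$, replace $g$ by $\zeta g$, and work on the torus $\R^3/(10\Z)^3$. Let
$\mathcal K$ be the set of divergence-free fields $w$ with
$\|w\|_{C^{6,1/2}}\le1/2$. For $w\in\mathcal K$ put $u=e_3+w$, so that
$u_3\ge1/2$. In the slab $|x_3|\le4$ solve by characteristics
\begin{equation}\label{impulse}
u\cdot\nabla m+\sum_jm_j\nabla u_j=g,\qquad m=0\ \text{ for }x_3\le-3 .
\end{equation}
Since $\Div u=0$, the field $\omega=\curl m$ satisfies
$u\cdot\nabla\omega-\omega\cdot\nabla u=\curl g$. Both equations have
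coefficients bounded in $C^{5,1/2}$, and characteristics cross the slab in
bounded time. Therefore
\[
\|m\|_{C^{5,1/2}}+\|\curl m\|_{C^{5,1/2}}\le C\|g\|_{C^7}.
\]

Let $\mathcal Tw$ be the Leray projection of $\zeta m$. It has the same mean
and the same curl as $\zeta m$, so the Schauder estimates give
$\|\mathcal Tw\|_{C^{6,1/2}}\le C\|g\|_{C^7}$. Thus $\mathcal T$ maps
$\mathcal K$ into itself when $g$ is small. The set $\mathcal K$ is convex
and compact in $C^2$. The map $\mathcal T$ is continuous from the $C^2$
topology to the $L^2$ topology, and these coincide on $\mathcal K$. By
Schauder's theorem there is $w\in\mathcal K$ with $\mathcal Tw=w$.

For this $w$ we have $u-m=\nabla\phi$ in $B_2$ for some $\phi$. The linear
operator applied to $m$ in \eqref{impulse} sends $\nabla\phi$ to
$\nabla(u\cdot\nabla\phi)$, and it sends $u$ to
$u\cdot\nabla u+\nabla|u|^2/2$. Hence $u\cdot\nabla u+\nabla P=g$ in $B_2$
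with $P=u\cdot m+(1-|u|^2)/2$.
\end{proof}

\subsection{One step of the construction}
We first treat the case without force.

\begin{lem}\label{l:key}
There is an absolute constant $C_0$ such that for every $\delta\in(0,1/2]$
there is a finite partition $\cF^0\cup\cU^0$ of $Q$ into cubes with
\[
\sum_{L\in\cU^0}\ell(L)^{2+\delta}\le\delta/2
\]
and the following property. For every divergence-free field of states $z$
in $Q$ with $|z|\le2$ there is a divergence-free field $y$, compactly
supported in $Q$, such that $|z+y|\le C_0$ and $z+y$ is a constant Euler
state on each $K\in\cF^0$.
\end{lem}

\begin{proof}
We use three dyadic lengths $\rho\gg r\gg t$, which will depend only on
$\delta$. Constants denoted by $C$ are absolute. Put $Q^a=(a,1-a)^3$. Fix
$\chi\in C_c^\infty(Q^{2\rho})$ with $\chi=1$ on $Q^{3\rho}$ and
$|\nabla^j\chi|\le C\rho^{-j}$ for $j\le2$.

{\em Step 1: making the field smooth.}
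Write $\rho=2^{-k}$, and let $W_1=z*\Psi_k$ in $Q^\rho$. By \eqref{Psi} and
Lemma~\ref{l:glue}, the field $z_1=z+\cL(\chi W_1)$ satisfies $|z_1|\le C$
in $Q$ and $z_1=z*\eta_k$ in $Q^{3\rho}$.

{\em Step 2: making the field piecewise constant.}
Lemma~\ref{l:ext} gives a divergence-free $\tilde z\in C^4_c(Q^{2\rho})$
that equals $z*\eta_k$ in $Q^{3\rho}$, with $\|\tilde z\|_{C^4}\le C_\rho$.
Regarded as a periodic field it has mean zero, so
\[
\tilde z(x)=\sum_{n\in\Z^3\setminus\{0\}}
\big(c_n\cos(2\pi n\cdot x)+c_n'\sin(2\pi n\cdot x)\big),
\qquad |c_n|+|c_n'|\le C_\rho|n|^{-4}.
\]
Each of the three components of $c_n$ and $c_n'$ annihilates $n$. Hence
$c_nh(n\cdot x)$ and $c_n'h(n\cdot x)$ are divergence-free for any bounded
function $h$ of one variable.

Truncate the series, and replace the cosine and the sine by their averages
over short equal subintervals of a period. This produces a periodic
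divergence-free field $z^\sharp$ of mean zero with
$|z^\sharp-\tilde z|\le\rho^2$. The truncation and the subintervals can be
chosen to depend only on $\rho$. So in $Q$ the field $z^\sharp$ is locally
constant off a finite family of planes that does not depend on $z$.

The periodic field $W_2=\Delta^{-1}(z^\sharp-\tilde z)$ is divergence-free,
and $\|W_2\|_{C^1}\le C\rho^2$. By Lemma~\ref{l:glue}, the field
$z_2=z_1+\cL(\chi W_2)$ satisfies $|z_2|\le C$ in $Q$ and $z_2=z^\sharp$ in
$Q^{3\rho}$. The planes cut $Q^{3\rho}$ into finitely many open convex
polyhedra $\Pi$. On each of them $z_2$ is a constant $c_\Pi$ with
$|c_\Pi|\le3$.

{\em Step 3: replacing constants by Euler states.}
Choose $\chi_\Pi\in C_c^\infty(\Pi)$ equal to $1$ at the points of $\Pi$
whose distance from $\partial\Pi$ exceeds $r$, with
$|\nabla^j\chi_\Pi|\le Cr^{-j}$ for $j\le2$. Using Lemma~\ref{l:mikado},
put
\[
W_\Pi(x)=r^2\big[\Delta^{-1}(M_{c_\Pi}-c_\Pi)\big](x/r),\qquad
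z_3=z_2+\sum_\Pi\cL(\chi_\Pi W_\Pi).
\]
We have $|W_\Pi|\le Cr^2$ and $|\nabla W_\Pi|\le Cr$, and the terms of the
sum have disjoint supports. Hence $|z_3|\le C_0$ with an absolute constant
$C_0$. In $\Pi$, at distance more than $r$ from $\partial\Pi$, we have
$z_3(x)=M_{c_\Pi}(x/r)$. We set $y=z_3-z$.

{\em Step 4: the partition.}
The field $z_3$ is a locally constant Euler state outside three sets, none
of which depends on $z$:
\begin{itemize}
\item the layer $Q\setminus Q^{3\rho}$, which is covered by $C\rho^{-2}$
closed dyadic cubes of side $\rho$;
\item the closed $r$-neighbourhood of $\bigcup\partial\Pi$, which is covered
by $C_\rho r^{-2}$ closed dyadic cubes of side $r$;
\item the walls of the rescaled pipes in $Q$, which are covered by
$C_rt^{-2}$ closed dyadic cubes of side $t$.
\end{itemize}
Choose $\rho$, then $r$, then $t$, so that
$C\rho^\delta+C_\rho r^\delta+C_rt^\delta\le\delta/2$. Let $\cU^0$ consist of
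the interiors of the maximal cubes of these three coverings. Let $\cF^0$
consist of the dyadic cubes of side $t$ that fill the rest of $Q$.
\end{proof}

Next we add the force and the energy inequality. Each unfinished cube
carries a positive dissipation density $\kappa$. This reserve pays for the
change in the work of the force.

\begin{prop}\label{p:step}
There is an absolute constant $C_1\ge1$ such that for every
$\delta\in(0,1/2]$ there are $\theta=\theta(\delta)>0$ and a partition
$\cF\cup\cU$ of $Q$ into a finite number $N(\delta)$ of cubes with
\begin{equation}\label{content}
\sum_{L\in\cU}\ell(L)^{2+\delta}\le\delta
\end{equation}
and the following property. Suppose that
\begin{equation}\label{small}
\|f\|_{C^7(\R^3)}\le\theta,\qquad 0<\kappa\le\theta,\qquad
\|\nabla f\|_{L^\infty}\le\theta\kappa,
\end{equation}
and that $z=(v,S,J)$ satisfies
\[
|z|\le1,\quad \Div v=0,\quad\Div S=f,\quad D[z]=\kappa\qquad\text{in }Q.
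\]
Then there is a field of states $y$ on $\R^3$, vanishing outside $Q$, such
that
\begin{itemize}
\item[(i)] $|z+y|\le C_1$ in $Q$, and the first two components of $y$ are
divergence-free in $\R^3$;
\item[(ii)] on each $K\in\cF$ we have $z+y=Z(u,P)$, where
$u,P\in C^1(\overline K)$ and $|\nabla u|\le1$;
\item[(iii)] $D[y]=-\kappa\sum_{K\in\cF}\one_K+\mu$ in $\R^3$, where $\mu$ is
a nonnegative measure carried by the faces of the cubes of $\cU$.
\end{itemize}
\end{prop}

\begin{proof}
Start from the partition of Lemma~\ref{l:key}. Divide each $K\in\cF^0$ into
$n^3$ equal cubes, and let $K^-$ be the cube that remains when the outer
layer of small cubes is removed. Let $\cF$ consist of the cubes $K^-$, and
let $\cU$ consist of $\cU^0$ and all the removed cubes. Each $K$ adds at
most $6n^{-\delta}$ to the sum in \eqref{content}. So \eqref{content} holds
for a large $n$ depending only on $\delta$.

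Below, $o(1)$ denotes a quantity that tends to zero as $\theta\to0$ for
fixed $\delta$, uniformly in $f$, $\kappa$ and $z$.

{\em Step 1: removing the sources.}
Define $b=(0,F,j)$ in $Q$ by
\[
F=\sum_i\Big(\int_0^{x_i}f_i\,dx_i\Big)e_i\otimes e_i,\qquad
j=\Big(\int_0^{x_1}(f\cdot v-\kappa)\,dx_1\Big)e_1 .
\]
Then $\|F\|_{C^4}+\|j\|_{L^\infty}\le C\theta$, and $z-b$ is
divergence-free. Apply Lemma~\ref{l:key} to $z-b$, and add the resulting
field to $z$. We obtain $z_1$ with $|z_1|\le C_0+o(1)$ and
\[
z_1=Z(u_K,P_K)+b\qquad\text{on }K\in\cF^0,
\]
where $u_K$ and $P_K$ are constants bounded in terms of $C_0$.

{\em Step 2: inserting forced solutions.}
Fix $K\in\cF^0$. Choose a vector $a$ with $|a|\ge\theta^{1/4}$ and
$|a-u_K|\le\theta^{1/4}$. Let $(\tilde u,\tilde P)$ be given by
Lemma~\ref{l:local} with $e=a/|a|$ and $g=f/|a|^2$. Then
$u=|a|\tilde u$, $P=P_K+|a|^2\tilde P$ is a classical solution with force
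$f$ in $B_2\supset\overline Q$, and
\[
\|u-u_K\|_{C^4}+\|P-P_K\|_{C^4}\le C\theta^{1/4}.
\]

Consider $Z(u,P)-z_1$ on $K$. Its first two components are divergence-free
and are $o(1)$ in $C^4$. We cut them off by Lemma~\ref{l:ext}, with $k=0$
and $K'=K^-$. The third component and its divergence
$f\cdot(u-v)+\kappa$ are both $o(1)$ in $L^\infty$. We multiply this
component by a fixed function in $C_c^\infty(K)$ that equals $1$ on $K^-$.

Add these corrections to $z_1$ for all $K\in\cF^0$, and call the result
$z_2=(v_2,S_2,J_2)$. Then $|z_2|\le C_0+o(1)$, and $z_2=Z(u,P)$ on each
$K^-$. The field $z_2-z$ is compactly supported in $Q$, and its first two
components are divergence-free.

{\em Step 3: restoring the energy inequality.}
By construction, $d:=D[z_2]$ is a bounded function on $Q$, and
$\|d\|_{L^\infty}=o(1)$. It vanishes on each $K^-$, because classical
solutions do not dissipate. Since $v_2-v$ has integral zero,
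\eqref{small} gives
\[
\int_Qd\,dx=\kappa+\int_Q\big(f-f(0)\big)\cdot(v_2-v)\,dx
\ge\kappa-C\theta\kappa\ge\kappa/2 .
\]

The closed cubes $\overline{K^-}$ are pairwise disjoint subsets of $Q$.
Hence $\Omega=Q\setminus\bigcup\overline{K^-}$ is a connected Lipschitz
domain. It depends only on $\delta$, and $|\Omega|\le1/2$ by
\eqref{content}. The average $\kappa'$ of $d$ over $\Omega$ therefore
satisfies $\kappa\le\kappa'=o(1)$.

We use Bogovskii's theorem \cite[Section III.3]{G}: on a bounded connected
Lipschitz domain, every $h\in L^4$ of mean zero is the divergence of a field
$I\in W^{1,4}_0$ with $\|I\|_{W^{1,4}}\le C_\Omega\|h\|_{L^4}$. Take
$h=d-\kappa'$ on $\Omega$, and extend $I$ by zero. By Sobolev embedding,
$\|I\|_{L^\infty}=o(1)$. For $L\in\cU$ let $a_L=\inf_Lx_1$, and define
\[
J_3=J_2+I+(\kappa'-\kappa)\sum_{L\in\cU}(x_1-a_L)\one_L\,e_1 .
\]
Adding $I$ changes the dissipation from $d$ to $\kappa'\one_\Omega$. The
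divergence of $(x_1-a_L)\one_Le_1$ equals $\one_L$ minus $\ell(L)$ times the
area measure on one face of $L$. So the last term lowers the density on
$\Omega$ to $\kappa$ and creates a nonnegative measure $\mu$ on faces.

Thus $y=(v_2,S_2,J_3)-z$, extended by zero, satisfies (iii). If $\theta$ is
small enough, it also satisfies (i) and (ii) with $C_1=C_0+1$.
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem~\ref{t:exist}]
Let $\kappa=\int f\cdot v_0\,dx$, and put
\[
S_0=\nabla\Delta^{-1}f+(\nabla\Delta^{-1}f)^T,\qquad
J_0=\nabla\Delta^{-1}(f\cdot v_0-\kappa).
\]
Then $z_0=(v_0,S_0,J_0)$ solves \eqref{lin} with $D[z_0]=\kappa$. Let
$A_0=1+\|z_0\|_{L^\infty}$ and $A_n=C_1^nA_0$.

Let $\delta_0=(2C_1)^{-3}$. Choose a nonincreasing sequence $\delta_n\to0$
such that
\begin{equation}\label{slow}
N(\delta_n)\le2^nN(\delta_0),\qquad
\theta(\delta_n)\ge2^{-n}\theta(\delta_0).
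\end{equation}
This is achieved by repeating each of the values
$\delta_0,\delta_0/2,\delta_0/3,\dots$ sufficiently many times. Let $\cU_0$
be a partition of $\T^3$ into cubes of a small side $\ell_0$.

{\em Induction.}
We construct solutions $z_n=(v_n,S_n,J_n)$ of \eqref{lin} on $\T^3$ and
finite families $\cU_n$ of disjoint cubes such that, for each $L\in\cU_n$,
\begin{equation}\label{ind}
\begin{gathered}
|v_n|\le A_n,\quad |S_n|\le A_n^2,\quad |J_n|\le A_n^3,\quad
D[z_n]=\kappa\qquad\text{in }L,\\
\ell(L)A_n\le2^{-n}\ell_0A_0 .
\end{gathered}
\end{equation}
This holds for $n=0$. Given $L=x_L+\ell Q\in\cU_n$, consider
\[
\tilde z(x)=\big(A_n^{-1}v_n,\ A_n^{-2}S_n,\ A_n^{-3}J_n\big)(x_L+\ell x).
\]
It solves \eqref{lin} in $Q$ with force
$\tilde f(x)=\ell A_n^{-2}f(x_L+\ell x)$ and with dissipation
$\tilde\kappa=\ell A_n^{-3}\kappa$. We have
\[
\|\tilde f\|_{C^7}\le\ell\|f\|_{C^7},\qquad
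\tilde\kappa\le\ell\kappa,\qquad
\frac{\|\nabla\tilde f\|_{L^\infty}}{\tilde\kappa}
=\ell A_n\frac{\|\nabla f\|_{L^\infty}}{\kappa}.
\]
By \eqref{slow} and \eqref{ind}, all three quantities are at most
$\theta(\delta_n)$ if $\ell_0$ is small, and the required smallness does not
depend on $n$.

So Proposition~\ref{p:step} applies with $\delta=\delta_n$ in every
$L\in\cU_n$. Undo the scaling and add all the resulting perturbations to
$z_n$. This defines $z_{n+1}$. Let $\cF_n$ and $\cU_{n+1}$ be the families of
all rescaled copies of cubes of $\cF$ and $\cU$. By (iii), the dissipation
is changed by removing the density $\kappa$ on the cubes of $\cF_n$ and
adding a nonnegative measure on faces. Hence $z_{n+1}$ solves \eqref{lin},
and $D[z_{n+1}]=\kappa$ in each cube of $\cU_{n+1}$. The amplitude bounds in
\eqref{ind} follow from (i). By \eqref{content}, the cubes of $\cU$ have
side at most $\delta_n^{1/3}\le1/(2C_1)$, which gives the last bound in
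\eqref{ind}.

{\em Convergence.}
Let $U_n$ be the union of the cubes of $\cU_n$. By \eqref{content},
$|U_n|\le\delta_0\cdots\delta_{n-1}$, which decays faster than any geometric
sequence. The difference $z_{n+1}-z_n$ vanishes outside $U_n$ and is bounded
by $2A_{n+1}^3$. Therefore $z_n$ converges in every $L^q$, $q<\infty$, to a
solution $z$ of \eqref{lin}.

The cubes of $\bigcup_n\cF_n$ cover almost all of $\T^3$, and on
$K\in\cF_n$ we have $z=z_{n+1}$. Hence $z=Z(u,P)$ almost everywhere, and
$(u,P)$ is a fixed point satisfying the local energy inequality. Moreover,
\begin{equation}\label{onK}
|u|\le A_{n+1},\qquad|\nabla u|\le A_{n+1}/\ell(K)\qquad
\text{on }K\in\cF_n .
\end{equation}

{\em Regularity.}
Fix $\tau\in(0,1)$, and put $X_n=\sum_{L\in\cU_n}\ell(L)^{2+\tau}$. As soon as
$\delta_n\le\tau$, \eqref{content} gives $X_{n+1}\le\delta_nX_n$. So $X_n$
also decays faster than any geometric sequence. By \eqref{slow}, for every
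$p<\infty$,
\begin{equation}\label{sum}
\sum_nA_{n+1}^p\sum_{K\in\cF_n}\ell(K)^{2+\tau}
\le N(\delta_0)\sum_n2^nA_{n+1}^pX_n<\infty .
\end{equation}

We now estimate $|u(x+h)-u(x)|$. If the segment from $x$ to $x+h$ lies in
one cube of $\bigcup_n\cF_n$, we use the gradient bound in \eqref{onK}.
Otherwise each endpoint is within $|h|$ of the boundary of its own cube, and
we use $|u(x)|+|u(x+h)|$. This gives
\[
\|u(\cdot+h)-u\|_{L^p}^p
\le C_p\sum_nA_{n+1}^p\sum_{K\in\cF_n}\ell(K)^3
\min\Big\{1,\frac{|h|}{\ell(K)}\Big\}
\le C|h|^{1-\tau},
\]
where the last step uses $\min\{1,a\}\le a^{1-\tau}$ and \eqref{sum}. Since
$\tau$ is arbitrary, (i) follows.

The velocity is $C^1$ on the union of the cubes of $\bigcup_n\cF_n$. The
complement of this open set is contained in the union of countably many
faces and the set $\bigcap_nU_n$. The latter has zero
$(2+\tau)$-dimensional Hausdorff measure because $X_n\to0$. This proves
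(ii).

Finally, $\|u\|_{L^2}^2\le\sum_nA_{n+1}^2\delta_0^n\le CA_0^2$, whatever the
value of $\ell_0$. Every velocity perturbation has integral zero, so
$u-v_0$ has mean zero on each cube of $\cU_0$. By Poincar\'e's inequality,
$\|u-v_0\|_{H^{-1}}\le C\ell_0A_0$. This gives (iii) for small $\ell_0$.
\end{proof}

\section{Behaviour of regular fixed points}\label{regular}

We now show that the regularity in Theorem~\ref{t:exist} cannot be improved.
In this section the velocity is not assumed to be bounded, and no energy
inequality is assumed.

\begin{thm}\label{t:rigid}
Let $f\in L^2$, $4/3<p\le3$ and $0<s<1$. Assume that either
\[
sp>1,\qquad\text{or}\qquad sp=1\ \text{ and }\ p\le2 .
\]
Then every fixed point with $u\in W^{s,p}$ obeys Bernoulli's law. In
particular $\int f\cdot u\,dx=0$, and if $p\ge2$, then $D=0$.
\end{thm}

The last sentence follows from Lemma~\ref{l:bern}, since
$W^{s,p}\subset L^3$ when $p\ge2$ and $sp\ge1$. The proof is a
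renormalization argument in the spirit of DiPerna and Lions \cite{DL}. Weak
forms of Bernoulli's law for planar and axisymmetric flows with a full
derivative in $L^2$ are central to the work of Korobkov, Pileckas and Russo
\cite{KPR}. Here only a fractional derivative is available.

Constants below may depend on $u$, $P$, $s$ and $p$. For $k\ge0$ write
$u_k=u*\eta_k$, $P_k=P*\eta_k$, $f_k=f*\eta_k$, and put
\[
R_k=(u\otimes u)*\eta_k-u_k\otimes u_k,\qquad H_k=P_k+\tfrac12|u_k|^2 .
\]
Mollifying \eqref{SE} and multiplying by $u_k$ gives
\begin{equation}\label{Hk}
u_k\cdot\nabla H_k=u_k\cdot(f_k-\Div R_k).
\end{equation}
All terms will be estimated by the local oscillation
\[
b_k(x)=\min_{c\in\R^3}
\Big(2^{3k}\int_{B(x,2^{-k})}|u(y)-c|^2\,dy\Big)^{1/2}.
\]
That the pressure depends quadratically on velocity increments is well
known; see \cite{C}. We need the following pointwise version.

\begin{lem}\label{l:point}
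At every point,
\begin{align*}
|R_k|&\le Cb_k^2, & |\nabla u_k|&\le C2^kb_k,\\
|P_k|&\le C+C\sum_{j<k}b_j^2, & |\nabla P_k|&\le C+C\sum_{j<k}2^jb_j^2 .
\end{align*}
\end{lem}

\begin{proof}
The first two bounds hold because $R_k$ and $\nabla u_k$ do not change when
a constant is subtracted from $u$. Since $\Div u=0$, for every constant $c$
we have $-\Delta P=\Div\Div\big((u-c)\otimes(u-c)\big)$. By \eqref{Psi},
\[
P_{j+1}-P_j=-\sum_{l,m}\partial_l\partial_m(\Psi_{j+1}-\Psi_j)*
\big((u-c)_l(u-c)_m\big).
\]
The kernels have the form $2^{3j}\phi(2^j\,\cdot\,)$ with fixed
$\phi\in C_c^\infty(B_1)$. Evaluate this identity and its gradient at $x$,
and then choose the best $c$. We get
\[
|P_{j+1}-P_j|+2^{-j}|\nabla(P_{j+1}-P_j)|\le Cb_j^2 .
\]
It remains to sum over $j<k$ and to note that $P_0$ is smooth.
\end{proof}

The next lemma supplies the cutoff function. The condition $sp\ge1$ enters
here: it allows all the oscillations to be dominated by a function with an
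integrable gradient.

\begin{lem}\label{l:G}
The function $g=1+\sum_k2^{spk}b_k^p$ is integrable. There is
$G\in W^{1,1}(\T^3)$ with $G\ge1$ and
\begin{equation}\label{G}
\sum_k2^{(sp-1)k}b_k^p\le CG .
\end{equation}
\end{lem}

\begin{proof}
Since $p>4/3$, we have $s\ge1/p>3/p-3/2$. Choose $s'\in(0,s)$ with
$s'>3/p-3/2$, so that $W^{s',p}(B_1)\subset L^2(B_1)$. After scaling, the
Sobolev--Poincar\'e inequality on $B=B(x,2^{-k})$ reads
\[
b_k(x)^p\le C2^{(3-s'p)k}\int_B\int_B
\frac{|u(y)-u(y')|^p}{|y-y'|^{3+s'p}}\,dy\,dy' .
\]
Integrating in $x$, we obtain
\[
2^{spk}\|b_k\|_{L^p}^p\le C2^{(s-s')pk}\int_{|h|<2^{1-k}}
\frac{\|u(\cdot+h)-u\|_{L^p}^p}{|h|^{3+s'p}}\,dh .
\]
The sum of $2^{(s-s')pk}$ over all $k$ with $2^k<2/|h|$ is at most
$C|h|^{-(s-s')p}$. Hence $g\in L^1$.

Define
\[
G=1+\sum_k2^{(sp-1)k}\,b_k^p*\eta_k .
\]
Since $\|\nabla\eta_k\|_{L^1}\le C2^k$ and $g\in L^1$, the series converges
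in $W^{1,1}$. If $|x-y|\le2^{-k-1}$, then
$B(x,2^{-k-1})\subset B(y,2^{-k})$, and so $b_{k+1}(x)\le Cb_k(y)$.
Therefore $b_{k+1}^p\le C\,b_k^p*\eta_k$. As $b_0$ is bounded, \eqref{G}
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rigid}]
Fix $\beta\in C_c^\infty(\R)$ and $\varphi\in C^\infty(\T^3)$. Let
$\chi\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$. For $M\ge1$ put
\[
E=\{G\le2M\},\qquad \chi_M=\chi(G/M),\qquad N=\Lambda M^{2/p},
\]
where the constant $\Lambda\ge1$ is chosen in Step 2. Constants $C$ do not
depend on $k$ or $M$, and constants $C_M$ do not depend on $k$. The function
$\chi_M$ belongs to $W^{1,1}$. Both it and its gradient vanish almost
everywhere outside $E$. By \eqref{G},
\begin{equation}\label{onE}
b_k\le CM^{1/p}\quad\text{and}\quad\lim_{k\to\infty}b_k=0\qquad\text{on }E.
\end{equation}

For $w\in\R^3$ and $\pi\in\R$ define
\[
F(w,\pi)=\beta\big(\pi+\tfrac12|w|^2\big)\chi(\pi/N)\,w,\qquad
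\Phi(w,\pi)=\beta'\big(\pi+\tfrac12|w|^2\big)\chi(\pi/N)\,w .
\]
Bounding the head and the pressure bounds the velocity:
\begin{equation}\label{speed}
\pi+\tfrac12|w|^2\in\operatorname{supp}\beta,\quad|\pi|\le2N
\qquad\Longrightarrow\qquad|w|\le CM^{1/p}.
\end{equation}
In particular $F$ and $\Phi$ are smooth and compactly supported, and
$|F|\le CM^{1/p}$. By \eqref{Hk},
\begin{equation}\label{renorm}
\Div F(u_k,P_k)=\Phi(u_k,P_k)\cdot(f_k-\Div R_k)+r_k,
\end{equation}
where
\[
r_k=N^{-1}\beta(H_k)\,\chi'(P_k/N)\,u_k\cdot\nabla P_k .
\]
All terms in \eqref{renorm} are smooth, so we may test with $\varphi\chi_M$.
The result is
\begin{equation}\label{tested}
\int\chi_M\big(F(u_k,P_k)\cdot\nabla\varphi
+\varphi\,\Phi(u_k,P_k)\cdot f_k\big)\,dx=-I_1-I_2-I_3,
\end{equation}
with
\begin{gather*}
I_1=\int\varphi\,F(u_k,P_k)\cdot\nabla\chi_M\,dx,\qquad
I_2=\int\varphi\chi_Mr_k\,dx,\\
I_3=\int R_k:\nabla\big(\varphi\chi_M\Phi(u_k,P_k)\big)\,dx .
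\end{gather*}

{\em Step 1: the flow into the region where $G$ is large.}
We have
\[
|I_1|\le CM^{1/p}M^{-1}\|\nabla G\|_{L^1}\le CM^{1/p-1}.
\]

{\em Step 2: the flow into the region where the pressure is large.}
Suppose first that $sp>1$. By \eqref{G}, on $E$ we have
$b_j^2\le CM^{2/p}2^{-2(sp-1)j/p}$. Lemma~\ref{l:point} then gives
$|P_k|\le\Lambda M^{2/p}$ on $E$, for a suitable $\Lambda$ independent of $k$
and $M$. With this choice $r_k=0$ on $E$, and $I_2=0$.

Suppose next that $sp=1$ and $p\le2$, and take $\Lambda=1$. By
Lemma~\ref{l:point} and \eqref{onE},
\[
|\nabla P_k|\le C+CM^{(2-p)/p}\sum_j2^jb_j^p\le CM^{2/p-1}g\qquad\text{on }E .
\]
Together with \eqref{speed} this yields
\[
|I_2|\le CM^{-2/p}M^{1/p}M^{2/p-1}\|g\|_{L^1}\le CM^{1/p-1}.
\]

{\em Step 3: the energy flux on $E$.}
We show that $I_3\to0$ as $k\to\infty$ for fixed $M$. By
Lemma~\ref{l:point} and \eqref{onE},
\[
|\nabla u_k|+|\nabla P_k|\le C_M\Big(1+\sum_{j\le k}2^jb_j\Big)
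\qquad\text{on }E.
\]
Hence
\[
|I_3|\le C_M\int_Eb_k^2\,(1+|\nabla G|)\,dx
+C_M\sum_{j\le k}2^j\int_Eb_k^2\,b_j\,dx .
\]
The first term tends to zero by \eqref{onE} and dominated convergence. For
the second, put $\alpha_j=2^{j/3}\|b_j\|_{L^3(E)}$. Since $p\le3$ and
$sp\ge1$, \eqref{onE} and Lemma~\ref{l:G} give
\[
\alpha_j^3\le C_M2^{spj}\|b_j\|_{L^p}^p\to0 .
\]
By H\"older's inequality the second term is at most
$C_M\alpha_k^2\sum_{j\le k}2^{-2(k-j)/3}\alpha_j$, which tends to zero.

{\em Step 4: the limits.}
Let $k\to\infty$ in \eqref{tested}. We have $(u_k,P_k)\to(u,P)$ almost
everywhere and $f_k\to f$ in $L^2$, and $F$, $\Phi$ are bounded. Thus
\[
\Big|\int\chi(G/M)\,\chi(P/N)\,
\big(\beta(H)\,u\cdot\nabla\varphi+\varphi\,\beta'(H)\,f\cdot u\big)\,dx\Big|
\le CM^{1/p-1}.
\]
Now let $M\to\infty$. Both cutoffs tend to $1$ almost everywhere, and $p>1$.
Dominated convergence gives \eqref{bern}.
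\end{proof}

\subsection{Removable singularities}
The quantity $\beta(H)u$ in \eqref{bern} grows only linearly in $u$, whereas
the energy flux $Hu$ is cubic. This has a simple consequence for the size of
the singular set.

\begin{thm}\label{t:remov}
Let $f$ be continuous, let $2\le q<\infty$, and put $q'=q/(q-1)$. Suppose
that a fixed point $u\in L^q$ is $C^1$ outside a closed set $\Sigma$ of
Hausdorff dimension less than $3-q'$. Then it obeys Bernoulli's law, and so
it is not anomalous.
\end{thm}

\begin{proof}
Outside $\Sigma$ the gradient of the pressure is continuous, so \eqref{bern}
holds there classically. Given $\varepsilon\in(0,1)$, cover $\Sigma$ by
finitely many open balls with radii $r_i$ such that
$\sum r_i^{3-q'}<\varepsilon$. Let $\zeta_i$ be a Lipschitz function with
values in $[0,1]$ that vanishes on the $i$th ball, equals $1$ outside its
double, and has $|\nabla\zeta_i|\le1/r_i$. Then $\zeta=\min_i\zeta_i$
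satisfies
\[
\|\nabla\zeta\|_{L^{q'}}^{q'}+|\{\zeta\ne1\}|\le C\varepsilon .
\]
Test \eqref{bern} with $\zeta\varphi$, where $\varphi$ is smooth, and let
$\varepsilon\to0$. The term containing $\nabla\zeta$ is at most
$C\|u\|_{L^q}\|\nabla\zeta\|_{L^{q'}}$, which tends to zero.
\end{proof}

In particular, isolated singularities of a fixed point never make it
anomalous, whether or not they are homogeneous. Letting $q\to\infty$ and
using Theorem~\ref{t:exist}(ii), we obtain statement (d) of the
introduction.

\section{Onsager's conjecture and the energy spectrum}\label{Onsager}

Theorems~\ref{t:exist} and \ref{t:rigid} together give the following form of
Onsager's conjecture for fixed points.

\begin{thm}\label{t:main}
Let $f$ be a nonzero smooth divergence-free force of mean zero on $\T^3$,
and let $s>0$. The Euler equations have an anomalous fixed point in $H^s$ if
and only if $s<1/2$. For $4/3<p\le3$ they have one in $W^{s,p}$ if $s<1/p$,
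and they have none if $s>1/p$.
\end{thm}

At $p=3$ the threshold is Onsager's exponent $1/3$. For every smaller $p$ in
this range it lies strictly below the value $3/p-2/3$ given by
Theorem~\ref{t:CET}.

To compare with the dyadic model, let
\[
a_j^2=\sum_{2^j\le|k|<2^{j+1}}|\hat u_k|^2
\]
be the shell energies of a fixed point of the Euler equations. By
Theorem~\ref{t:rigid},
\begin{equation}\label{spec}
\int f\cdot u\,dx\ne0\qquad\Longrightarrow\qquad\sum_j2^ja_j^2=\infty .
\end{equation}
Hence the law $a_j\sim2^{-5j/6}$ of the dyadic fixed point, which is the
global attractor of the model \cite{CFP2}, is not the law of any anomalous
fixed point of the Euler equations. In terms of the spectral density
$E(2^j)=2^{-j}a_j^2$, \eqref{spec} says that a steady cascade cannot have a
power law steeper than $|k|^{-2}$. Kolmogorov's density $|k|^{-5/3}$
corresponds to $a_j\sim2^{-j/3}$ and is compatible with this bound.

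The same conclusion can be phrased in terms of intermittency \cite{CS}. If
the eddies of size $2^{-j}$ fill a fraction $2^{-(3-d)j}$ of the volume, the
appropriate coefficient in \eqref{dyadic} is $\lambda=2^{(5-d)/2}$. The fixed
point of the model is then $a_j\sim2^{-(5-d)j/6}$, and it dissipates energy
for every $d\in[0,3]$. For the Euler equations, \eqref{spec} excludes every
$d<2$. The solutions of Theorem~\ref{t:exist} with $\int f\cdot u\,dx>0$
satisfy $\limsup_j j^{-1}\log_2a_j=-1/2$, which is the exponent of $d=2$.
For steady flows this confirms the suggestion made in \cite{S2} and
identifies the limiting dimension.

In the viscous dyadic model, the dissipation of the fixed point tends to a
positive limit as the viscosity vanishes \cite{CF}. For the Navier--Stokes
equations such behaviour has the following necessary condition.

\begin{cor}
Let $\nu_n\to0$, and let $u^n\in H^1(\T^3)$ be stationary solutions of the
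Navier--Stokes equations with viscosity $\nu_n$ and a fixed force
$f\in L^2$. If $\liminf_n\nu_n\|\nabla u^n\|_{L^2}^2>0$, then
$\|u^n\|_{H^{1/2}}\to\infty$.
\end{cor}

\begin{proof}
Otherwise a subsequence converges weakly in $H^{1/2}$, and strongly in $L^2$,
to a fixed point $u$ of the Euler equations. Along this subsequence
\[
\nu_n\|\nabla u^n\|_{L^2}^2=\int f\cdot u^n\,dx\to\int f\cdot u\,dx,
\]
and the limit is zero by Theorem~\ref{t:rigid}.
\end{proof}

\begin{rem}
We have not treated the endpoint $s=1/p$ for $2<p<3$, or the range
$p\le4/3$. We do not claim that the solutions of Theorem~\ref{t:exist} are
bounded, or that they are limits of Navier--Stokes flows. Stationarity is
essential to the proof of Theorem~\ref{t:rigid}. For time-dependent flows
the equation for the head contains the additional source $\partial_tP$, so
the pressure can pass energy to small scales without any fluid moving there.
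Our results show that a cascade with the exponent $5/6$ of the dyadic model
would have to be unsteady.
\end{rem}

\end{document}
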